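\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corolletter}[thmletter]{Corollary}
\numberwithin{equation}{section}

\newcommand{\p}[1]{\par\medskip\noindent{\bf #1.}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}

\title{Algebraically hyperbolic groups of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an algebraically hyperbolic group which has a finite $3$-dimensional classifying space and is not hyperbolic; it does not even embed into a hyperbolic group. In particular, Gromov's question on groups without Baumslag--Solitar subgroups has a negative answer in dimension $3$. The earlier counter-examples have dimension $4$. The construction also gives a closed aspherical $4$-manifold whose fundamental group is algebraically hyperbolic but not hyperbolic.

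We further show that the three weakenings of hyperbolicity compared by Gardam, Kielak and Logan, which agree in cohomological dimension $2$, are pairwise distinct in cohomological dimension $3$.
\end{abstract}

\maketitle

\section{Introduction}

A torsion-free hyperbolic group has a finite classifying space, and each of its non-trivial elements has infinite cyclic centraliser. Questions going back to Gromov ask whether properties of this kind are enough to recover the geometry. Gardam, Kielak and Logan \cite{GKL} studied three candidates for the algebraic property.

\begin{definition}
A torsion-free group $G$ is
\begin{enumerate}
\item \emph{$\BS$-free} if none of the groups $\BS(m,n)=\langle a,t\mid t^{-1}a^mt=a^n\rangle$, $mn\neq0$, embeds into $G$;
\item \emph{weakly algebraically hyperbolic (weakly AH)} if $\Z^2$ does not embed into $G$, and $x^m$ is never conjugate to $x^n$ when $x\neq1$ and $|m|\neq|n|$;
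\item \emph{algebraically hyperbolic (AH)} if non-trivial elements have abelian centralisers, and no group $H\rtimes\Z$ with $H\neq1$ locally cyclic embeds into $G$.
\end{enumerate}
\end{definition}

They proved that the inclusions $\text{AH}\subset\text{weakly AH}\subset\text{$\BS$-free}$ hold and are proper \cite[Theorem 6.11]{GKL}, and that they become equalities in cohomological dimension $2$ \cite[Theorem 4.2]{GKL}. Their work is organised around the following two questions \cite[Questions 1.1 \& 1.2]{GKL}.

\begin{question}
\label{qn:BS}
Is every $\BS$-free group with a finite classifying space of dimension at most $3$ hyperbolic?
\end{question}

\begin{question}
\label{qn:WAH}
Is every weakly AH group with a finite classifying space of dimension at most $3$ hyperbolic?
\end{question}

The hypotheses are dictated by earlier examples. Brady \cite{Brady} found a finitely presented subgroup of a hyperbolic group with no finite classifying space. Italiano, Martelli and Migliorini \cite{IMM} then found a non-hyperbolic subgroup of a hyperbolic group which does have a finite classifying space, and Martelli \cite{Martelli} has since shown that this space can be taken to be locally $\operatorname{CAT}(0)$. These last examples have cohomological dimension $4$. On the positive side, both questions have affirmative answers for $3$-manifold groups, by geometrisation, and a recent preprint \cite{OpenAI} gives an affirmative answer for one-relator groups.

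\p{A counter-example of dimension {\boldmath$3$}}
Our main result answers Questions \ref{qn:BS} and \ref{qn:WAH} in the negative, and does so within the smallest of the three classes.

\begin{thmletter}[Theorem \ref{thm:main}]
\label{thm:main:intro}
There exists a group $G$ such that:
\begin{enumerate}
\item $G$ has a finite $3$-dimensional classifying space, and has cohomological dimension $3$;
\item every non-trivial element of $G$ has infinite cyclic centraliser, so that $G$ is AH, weakly AH and $\BS$-free;
\item $G$ is not hyperbolic, and embeds into no hyperbolic group.
\end{enumerate}
\end{thmletter}

The examples of \cite{IMM,Martelli} are $\BS$-free because they lie in hyperbolic groups. The possibility of a stronger counter-example, lying in no hyperbolic group, is raised in the introduction of \cite{GKL}. Theorem \ref{thm:main:intro} provides one.

\p{Aspherical manifolds}
Our group $G$ is the fundamental group of a compact $4$-manifold with boundary. Doubling this manifold gives the following, in which the dimension is least possible by geometrisation.

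\begin{corolletter}[Corollary \ref{cor:closed}]
\label{cor:closed:intro}
There exists a closed aspherical smooth $4$-manifold whose fundamental group is AH, but is not hyperbolic and embeds into no hyperbolic group.
\end{corolletter}

\p{Separating the definitions}
In \cite{GKL}, weakly AH groups are separated from $\BS$-free groups in cohomological dimension $3$. They are separated from AH groups by Adian's central extensions of free Burnside groups, whose dimension is shown there to be either $3$ or $\infty$, and \cite[Question 1.4]{GKL} asks whether every finitely generated cyclic extension of an infinite torsion group has infinite cohomological dimension. We observe that Ol'shanskii's description of the relation module of a free Burnside group quickly gives a negative answer. Together with Theorem \ref{thm:main:intro}, this lengthens the chain of inclusions of \cite{GKL} and makes it proper in a single dimension.

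\begin{thmletter}[Theorem \ref{thm:chain}]
\label{thm:chain:intro}
Among finitely generated groups of cohomological dimension $3$, each of the inclusions
\[
\text{hyperbolic}\subset\text{AH}\subset\text{weakly AH}\subset\text{$\BS$-free}
\]
is proper. The first is proper even among groups with finite $3$-dimensional classifying spaces.
\end{thmletter}

For the second and third inclusions the dimension is optimal, by \cite[Theorem 4.2]{GKL}. We do not decide whether these two are proper for groups with finite classifying spaces, nor do we settle Questions \ref{qn:BS} and \ref{qn:WAH} in dimension $2$.

\p{The construction}
We build directly on Martelli's work \cite{Martelli}. He starts from a linear automorphism of a $4$-torus, commuting with a dihedral group of order $10$. The quotient orbifold is singular along a surface, and has special points whose links are $3$-spheres singular along the figure-eight knot. He removes these points, takes a cover with branching of order $3$, and shows that the resulting mapping torus is a hyperbolic $5$-manifold by tessellating it with regular ideal cross-polytopes. Its fibre has flat boundary, and so the fibre group contains $\Z^2$. As in \cite{IMM}, these subgroups are removed by coning off the boundary of a finite cover, and it is this step which raises the cohomological dimension from $3$ to $4$.

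We branch with order $4$ and keep the boundary. In the manner of Gromov and Thurston \cite{GT}, the mapping torus is still locally $\operatorname{CAT}(-1)$. However, the boundary of the fibre now consists of \emph{hyperbolic} $3$-manifolds, so nothing needs to be coned off. The boundary subgroups are also what prevents an embedding into a hyperbolic group.

The torus (up to a finite cover), its automorphism, the figure-eight link and the tessellation by cross-polytopes are all due to Martelli. We need the tessellation in a form which is compatible with other branched covers, so we derive it in coordinates. As a result, our proofs do not depend on \cite{Martelli}, and in particular not on its computer-assisted part.

\p{Outline of the paper}
In Section \ref{sec:manifold} we define a compact $4$-manifold $M$ and identify its boundary. In Section \ref{sec:layers} we describe the tessellation. In Section \ref{sec:centralisers} we use it to prove that $M$ is aspherical and that $G=\pi_1(M)$ has cyclic centralisers. In Section \ref{sec:nonhyp} we prove Theorem \ref{thm:main:intro} and Corollary \ref{cor:closed:intro}, and in Section \ref{sec:chain} we prove Theorem \ref{thm:chain:intro}.


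\section{A four-manifold with hyperbolic boundary}
\label{sec:manifold}
In this section we define the manifold $M$, as a branched cover of a punctured $4$-torus. The indices $i$ and $j$ always lie in $\Z/5$.

\subsection{Five tori}
Let
\[
V=\Big\{x\in\R^{\Z/5}:\sum x_i=0\Big\},\qquad \Lambda=V\cap\Z^{\Z/5},\qquad T=V/\Lambda,
\]
and define $\varphi\colon V\to V$ by $\varphi(x)_i=x_{i-1}+x_{i+1}$. Then $\varphi^2+\varphi=1$, so $\varphi$ restricts to an automorphism of $\Lambda$ and acts on $T$. Its eigenvalues are $(-1\pm\sqrt5)/2$, each with multiplicity two. In particular, the eigenvalues of $\varphi^n$ are irrational for all $n\neq0$.

For $n\in\Z$ set $\ell_{n,i}(x)=\varphi^n(x)_i$. We have $\ell_{n-1,i}=\ell_{n,i}+\ell_{n+1,i}$, and
\[
\ell_{-1,i}=-(x_{i-2}+x_{i+2}),\qquad \ell_{0,i}=x_i,\qquad \ell_{1,i}=x_{i-1}+x_{i+1}.
\]
Write $T_i$ for the kernel of the epimorphism
\[
q_i=(\ell_{0,i},\ell_{1,i})\colon T\to\R^2/\Z^2,
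\]
and $V_i\leqslant V$ for its tangent plane.

The substitution $x_i=u_i-u_{i-1}$ identifies $V$ with the space of functions $u\colon\Z/5\to\R$ modulo constants, and $\Lambda$ with the image of the integer-valued functions. In these coordinates
\begin{equation}
\label{eq:roots}
\ell_{0,i}=u_i-u_{i-1},\qquad \ell_{-1,i}=u_{i+1}-u_{i+3}.
\end{equation}

\begin{lemma}
\label{lem:tori}
Each $T_i$ is a $\varphi$-invariant $2$-torus. If $i\neq j$ then $T_i\cap T_j=\{0\}$ and $V=V_i\oplus V_j$.
\end{lemma}

\begin{proof}
By the recurrence, $T_i$ is the common kernel of $\ell_{n,i},\ell_{n+1,i}\colon T\to\R/\Z$ for any $n$, and so is $\varphi$-invariant. By \eqref{eq:roots} it consists of the classes of those $u\colon\Z/5\to\R/\Z$ which are invariant under the reflection $k\mapsto 2i-1-k$, and so is a $2$-torus. A function invariant under two distinct reflections of $\Z/5$ is constant. Applying this to $\R/\Z$-valued and to $\R$-valued functions gives the second assertion.
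\end{proof}

\subsection{The branched cover}
The fundamental group of $\R^2/\Z^2\smallsetminus\{0\}$ is free of rank two. Map it onto the quaternion group of order $8$. The loop around the puncture is the commutator of a basis, so its image has order $2$. Filling in the punctures of the corresponding cover gives a closed surface $S$ and a branched cover $c\colon S\to\R^2/\Z^2$, which has local degree $2$ at every point over $0$ and is unbranched elsewhere.

Let $X$ be a connected component of
\[
\big\{(x,s_0,\dots,s_4)\in(T\smallsetminus\{0\})\times S^5 : q_i(x)=c(s_i)\text{ for all }i\big\},
\]
and let $p\colon X\to T\smallsetminus\{0\}$ be the projection. By Lemma \ref{lem:tori}, at most one of the submersions $q_i$ vanishes at any $x\neq0$. Hence $X$ is an oriented smooth $4$-manifold and $p$ is a finite branched cover. It is modelled on $(y,z)\mapsto(y,z^2)$, with $(y,z)\in\R^2\times\mathbb C$, at every point over $\bigcup T_i$, and is unbranched elsewhere.

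\begin{definition}
Let $M\subset X$ be the preimage of the complement of a small open round ball centred at $0\in T$, and let $G=\pi_1(M)$.
\end{definition}

Thus $M$ is a compact connected $4$-manifold with non-empty boundary, and $X$ is $M$ with an open collar attached.

To identify $\partial M$ we use the involutions $\rho_i$ of $V$ given by $\rho_i(x)_j=-x_{2i-j}$. They preserve $\Lambda$ and commute with $\varphi$, and the fixed subspace of $\rho_i$ is $V_i$. They generate a dihedral group $D$ of order $10$, whose elements of order $5$ are cyclic shifts of the coordinates.

\begin{lemma}
\label{lem:boundary}
Every component of $\partial M$ is a closed hyperbolic $3$-manifold.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive fifth root of unity, and identify $V$ with $\mathbb C^2$ using the coordinates $z_k=\sqrt{-1}\sum_j x_j\zeta^{kj}$ for $k=1,2$. Then $D$ is generated by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^2z_2)$ and by complex conjugation, which is $\rho_0$. So $S^3/D$ is the quotient of the lens space $L(5,2)$ by its standard involution. Classically, this is a $3$-sphere whose branch set is the two-bridge knot of type $(5,2)$, that is, the figure-eight knot.

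The map $S^3\to S^3/D$ has local degree $2$ along the five circles $S^3\cap V_i$, which form the preimage of the knot. Hence, for a component $L$ of $\partial M$, the composition $L\to S^3\to S^3/D$ has local degree $4$ at every point over the knot and is unbranched elsewhere. In other words, $L$ is a manifold cover of the orbifold obtained by labelling the figure-eight knot with $4$. The figure-eight orbifolds with label at least $4$ are hyperbolic \cite{Thurston,HLM}, and so $L$ is hyperbolic.
\end{proof}

\begin{lemma}
\label{lem:lift}
There exist $r\geqslant1$ and a homeomorphism $\psi\colon X\to X$ with $p\psi=\varphi^rp$.
\end{lemma}

\begin{proof}
We have $q_i\varphi=Aq_i$, where $A(a,b)=(b,a-b)$. A free group of rank two has finitely many subgroups of index $8$, so some $A^k$ with $k\geqslant1$ lifts to a homeomorphism $\widetilde A$ of $S$. Then $\varphi^k\times\widetilde A\times\dots\times\widetilde A$ preserves the set used to define $X$. This set has finitely many components, so a positive power of the map preserves $X$.
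\end{proof}


\section{Layers of cross-polytopes}
\label{sec:layers}
In this section we thicken $T\smallsetminus\{0\}$ to a $5$-manifold tessellated by cross-polytopes, following the idea of \cite{Martelli}. Each layer of the tessellation interpolates between two triangulations of $T$.

\subsection{Triangulations}
Let $\cH_n$ be the family of hyperplanes $\{\ell_{n,i}=k\}$ in $V$, where $i\in\Z/5$ and $k\in\Z$. Write $\sigma_n$ for the polyhedral decomposition of $V$ cut out by $\cH_n$, and $\tau_n$ for that cut out by $\cH_{n-1}\cup\cH_n$. Both $\tau_n$ and $\tau_{n+1}$ refine $\sigma_n$, and $\varphi^n$ carries $\sigma_n$ to $\sigma_0$ and $\tau_n$ to $\tau_0$.

By \eqref{eq:roots}, $\tau_0$ is cut out by all of the hyperplanes $u_i-u_j\in\Z$, and so is the Coxeter triangulation of type $\widetilde A_4$. Therefore every $\tau_n$ is a triangulation with vertex set $\Lambda$.

Each $4$-cell of $\sigma_0$ is an integral translate of $\{x\in[0,1]^5:\sum x_i=k\}$ for some $k\in\{1,2,3,4\}$, which we call its \emph{type}. The map $x\mapsto-x$ exchanges types $k$ and $5-k$. Cells of types $1$ and $4$ are simplices, and we call the others \emph{rectified simplices}. Our model for these is
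\[
R=\Big\{x\in[0,1]^5:\sum x_i=2\Big\}.
\]
The five facets $x_i=1$ of $R$ are tetrahedra, and across each lies a simplex. The five facets $x_i=0$ are octahedra, and across each lies a cell of type $3$, namely the image of $R$ under the point reflection in the centre of the octahedron. Every $3$-face of $\sigma_0$ is a facet of a rectified simplex.

The only faces of $\sigma_0$ which are not simplices are the rectified simplices and the octahedra. A simplex of $\sigma_0$ contains no lattice points besides its vertices, and so belongs to both $\tau_0$ and $\tau_1$.

\subsection{One cross-polytope}
The ten vertices of $R$ are
\[
a_i=e_{i-2}+e_{i+2}\quad\text{and}\quad b_i=e_{i-1}+e_{i+1}.
\]
Let $P\subset R\times\R$ be the convex hull of the points $(a_i,1)$ and $(b_i,0)$, which we again call $a_i$ and $b_i$. For $I\subseteq\Z/5$, let $S_I\subset P$ be the convex hull of $\{a_i:i\in I\}\cup\{b_i:i\notin I\}$. Finally, define functions on $R$ by
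\[
f^-(x)=\sum_i\max(0,a_i\cdot x-1),\qquad f^+(x)=1-\sum_i\max(0,b_i\cdot x-1).
\]

\begin{lemma}
\label{lem:polytope}
We have $P=\{(x,t):f^-(x)\leqslant t\leqslant f^+(x)\}$, and the $32$ sets $S_I$ are the $4$-simplices of a triangulation of $\partial P$. Moreover:
\begin{enumerate}
\item eleven of them form the graph of $f^-$, and project to the $4$-simplices of $\tau_0$ in $R$;
\item eleven form the graph of $f^+$, and project to the $4$-simplices of $\tau_1$ in $R$;
\item the other ten form the pairs $S_{\{i-1,i+1\}}$, $S_{\{i-1,i,i+1\}}$, and the union of such a pair is the part of $P$ over the octahedron $x_i=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hyperplanes of $\cH_{-1}$ which meet the interior of $R$ are $a_i\cdot x=1$, and those of $\cH_1$ are $b_i\cdot x=1$. Hence $f^-$ is convex and is affine on the simplices of $\tau_0$, while $f^+$ is concave and is affine on the simplices of $\tau_1$. Both equal $1$ at each $a_i$ and $0$ at each $b_i$. Their graphs are therefore the lower and upper boundaries of $P$.

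For a vertex $v$ of $R$, the hyperplane $v\cdot x=1$ strictly separates $v$ from the vertices whose supports are disjoint from that of $v$, and contains the remaining vertices. The pairs with disjoint supports are $\{a_i,b_i\}$, $\{a_i,a_{i+2}\}$ and $\{b_i,b_{i+1}\}$. A set of vertices lies in a common closed cell of an arrangement precisely when no hyperplane strictly separates two of them. So the $4$-simplices of $\tau_0$ in $R$ correspond to the sets $I$ containing no pair $\{i,i+2\}$, that is, to $I=\emptyset$, $\{i\}$ and $\{i,i+1\}$. Those of $\tau_1$ correspond to the sets $I$ whose complement is $\emptyset$, $\{i\}$ or $\{i,i+2\}$. This proves (1) and (2), and leaves the ten sets in (3).

Over a simplicial face of $R$ the projection $P\to R$ is injective, so it remains to consider the octahedra. By symmetry we may take $x_0=0$. In the coordinates
\[
\alpha=x_1+x_2-1,\qquad\beta=x_1+x_3-1,\qquad\gamma=x_2+x_3-1
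\]
this octahedron is $|\alpha|+|\beta|+|\gamma|\leqslant1$, and its three axes are $a_1a_4$, $b_3b_2$ and $b_0a_0$ respectively. On it we have
\begin{equation}
\label{eq:oct}
f^-=|\alpha|+\max(0,\gamma),\qquad f^+=1-|\beta|-\max(0,-\gamma).
\end{equation}
The part of $P$ over the octahedron is thus a bipyramid, with apexes $a_0$ and $b_0$, on the tetrahedron $a_1a_4b_2b_3$ given by $\gamma=0$. Its two halves are $S_{\{4,0,1\}}$ and $S_{\{4,1\}}$.
\end{proof}

Let $O\subset\R^5$ be the regular cross-polytope, with vertices $\pm e_i$. By Lemma \ref{lem:polytope}, the assignment $e_i\mapsto a_i$, $-e_i\mapsto b_i$ extends to a simplicial isomorphism $\partial O\to\partial P$. Coning from the barycentres gives a PL homeomorphism, with which we identify $O$ and $P$.

We refer to the $3$-faces of $O$ as \emph{ridges}. The five ridges $S_{\{i-1,i+1\}}\cap S_{\{i-1,i,i+1\}}$ are \emph{special}, and the others are \emph{ordinary}. Apart from the special ridges and the ten facets in Lemma \ref{lem:polytope}(3), every proper face of $O$ lies in the graph of $f^-$ or of $f^+$.

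\subsection{Stacking the layers}
Define $w\colon V\to\R$ to be $f^+-f^-$ on cells of type $2$, to satisfy $w(x)=w(-x)$ on cells of type $3$, and to vanish on the simplices of $\sigma_0$. By \eqref{eq:oct}, on an octahedron we have
\[
w=1-|\alpha|-|\beta|-|\gamma|.
\]
This is centrally symmetric, so $w$ is a well-defined, $\Lambda$-periodic, non-negative PL function. It is concave on each cell, and so is positive exactly on the relative interiors of the rectified simplices and of the octahedra.

Over each cell of type $2$ we place a copy of $P$ in the region $0\leqslant t\leqslant w(x)$ of $V\times\R$, by the map $(x,t)\mapsto(x,t-f^-(x))$. Over cells of type $3$ we place the images of these copies under $(x,t)\mapsto(-x,t)$. By \eqref{eq:oct}, two copies which meet over an octahedron are glued there by the map
\begin{equation}
\label{eq:glue}
(\alpha,\beta,\gamma,t)\mapsto(-\alpha,-\beta,-\gamma,t-\gamma),
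\end{equation}
which is affine and exchanges the two halves of the bipyramid. We call these copies of $P$ the \emph{cells of layer $0$}.

Now set $w_n=w\circ\varphi^n$, and define $h_n$ for all $n\in\Z$ by $h_0=0$ and $h_{n+1}=h_n+w_n$. The PL homeomorphism
\[
\Phi(x,t)=(\varphi(x),t-w(x))
\]
satisfies $\Phi^n(x,t)=(\varphi^n(x),t-h_n(x))$. The \emph{cells of layer $n$} are the images under $\Phi^{-n}$ of those of layer $0$. They lie between the graphs of $h_n$ and $h_{n+1}$, one over each rectified simplex of $\sigma_n$. All of their vertices lie in $\Lambda\times\{0\}$.

Everything descends to $T\times\R$, where we set
\begin{align*}
Y&=\{(x,t)\in T\times\R: h_{-m}(x)<t<h_m(x)\text{ for some }m\geqslant1\},\\
\Sigma&=Y\cap\Big(\bigcup T_i\times\R\Big).
\end{align*}
We check local statements about $Y$ in $V\times\R$; in particular, incidences are counted there.

\begin{proposition}
\label{prop:Y}
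\leavevmode
\begin{enumerate}
\item $Y$ is an open subset of $(T\smallsetminus\{0\})\times\R$, and its fibre over each $x\neq0$ is an interval containing $0$.
\item The cells, with their vertices removed, form a locally finite PL decomposition of $Y$, in which faces of copies of $O$ are identified by simplicial isomorphisms.
\item $\Sigma$ is the union of the special ridges.
\item The maps $\Phi$ and $\rho_i\times\mathrm{id}$ preserve $Y$, and send cells to cells by symmetries of $O$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the \emph{carrier} of a point we mean the smallest face containing it. If $w_n(x)=0$ then the carrier of $x$ in $\sigma_n$ is a simplex on which $w_n$ vanishes, and this simplex is also the carrier of $x$ in both $\tau_n$ and $\tau_{n+1}$.

Suppose that $x\notin\Lambda$ and that $w_n(x)=0$ for all large $n$. Then some edge, with direction vector $e$ say, belongs to $\tau_n$ for all large $n$. So $\varphi^n(e)$ lies in the finite set of edge vectors of $\tau_0$ for all large $n$, and a non-trivial power of $\varphi$ fixes $e$, which is impossible. The same argument applies as $n\to-\infty$. Hence $w_n(x)>0$ for infinitely many positive and infinitely many negative $n$. As every $h_n$ is continuous and vanishes on $\Lambda$, this proves (1). It also shows that $Y$ is the union of the cells minus their vertices. This union is locally finite, because the open set $h_{-m}<t<h_m$ meets only finitely many layers.

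Within a layer, the identifications over octahedra are simplicial by \eqref{eq:glue}. All other identifications take place in the graphs of the functions $h_n$, where the faces project affinely to simplices of $\tau_n$. If a point $(x,t)$ lies on the graphs of both $h_m$ and $h_n$, with $m<n$, then $w_k(x)=0$ for $m\leqslant k<n$. By the first paragraph, $x$ has the same carrier in $\tau_m$ and $\tau_n$, and $h_m=h_n$ on it. This proves (2).

The preimage of $T_i$ in $V$ is a union of planes, and is a subcomplex of $\tau_0$. Each of these planes lies in a hyperplane $x_i\in\Z$, and by Lemma \ref{lem:tori} in no other hyperplane of $\cH_0$. So a dense subset of it lies in the interiors of $3$-faces of $\sigma_0$ on which $x_i$ is constant. These faces are octahedra, as the tetrahedra are not subdivided in $\tau_0$. The preimage of $T_i$ is therefore the union of the squares $\gamma=0$ in these octahedra, and the part of layer $0$ over such a square is a special ridge. Since $T_i$ is $\varphi$-invariant, (3) follows.

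Assertion (4) holds for $\Phi$ by definition. Each $\rho_i$ is the composition of $x\mapsto-x$ with a dihedral permutation of the coordinates. The former respects layer $0$ by construction, and the latter does so because it permutes the $a_j$ among themselves and the $b_j$ among themselves. Both commute with $\varphi$, and hence respect every layer.
\end{proof}

\begin{lemma}
\label{lem:valence}
There are exactly two cells around each special ridge, and exactly three around each ordinary ridge.
\end{lemma}

\begin{proof}
An interior point of a special ridge of layer $n$ lies strictly between the graphs of $h_n$ and $h_{n+1}$, over the interior of an octahedron of $\sigma_n$. It therefore lies in exactly two cells.

An ordinary ridge is the graph of some $h_n$ over a $3$-simplex $\delta$ of $\tau_n$. This simplex lies in a hyperplane of $\cH_m$, and hence in a $3$-face $F$ of $\sigma_m$, for some $m\in\{n-1,n\}$.

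If $k\neq m$ then $\delta$ lies in no hyperplane of $\cH_k$. Indeed, if $\ell_{k,i}$ and $\ell_{m,j}$ are proportional then they vanish on $V_i+V_j$, so $i=j$, and then $\varphi^{k-m}$ has a rational eigenvalue. We deduce the following.
\begin{itemize}
\item[$(*)$] If $k\neq m$ and $\delta$ belongs to $\tau_k$ or $\tau_{k+1}$, then the interior of $\delta$ lies in the interior of a rectified simplex of $\sigma_k$. So $w_k$ is positive there, and exactly one cell of layer $k$ lies over it.
\end{itemize}

Suppose that $F$ is a tetrahedron. Then $\delta=F$ belongs to both $\tau_m$ and $\tau_{m+1}$, and $h_m=h_{m+1}$ on it. As $F$ separates a simplex from a rectified simplex, the ridge lies in one cell of layer $m$. By $(*)$ it lies in one cell of each of the layers $m-1$ and $m+1$, and in no other layer.

Suppose that $F$ is an octahedron. Then $w_m>0$ on the interior of $\delta$, and the ridge lies in two cells of layer $m$. By $(*)$ it lies in exactly one further cell, which is in layer $m-1$ if $n=m$ and in layer $m+1$ if $n=m+1$.
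\end{proof}


\section{Centralisers}
\label{sec:centralisers}
In this section we prove that $M$ is aspherical and that centralisers in $G$ are cyclic. We do this by putting a complete locally $\operatorname{CAT}(-1)$ metric on
\[
W=\{(\xi,t)\in X\times\R:(p(\xi),t)\in Y\}.
\]
By Proposition \ref{prop:Y}(1), $W$ deformation retracts to $X\times\{0\}$, and hence to $M$. The map $W\to Y$ is a finite cover branched along the subcomplex $\Sigma$, with local degree $2$, and so $W$ inherits a decomposition into copies of $O$.

\subsection{The metric}
View $O$, without its vertices, as a regular ideal polytope in the Klein model of $\HH^5$. Its facets have outward Lorentzian normals $(1,\pm1,\dots,\pm1)$. These have squared norm $4$, and normals of adjacent facets have inner product $2$. Hence the dihedral angles have cosine $-1/2$, and equal $2\pi/3$.

Every simplicial isomorphism between proper faces of $O$ is the restriction of a symmetry of $O$, and so is a hyperbolic isometry. Thus $Y$ and $W$ acquire piecewise hyperbolic path metrics.

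Let $C_\theta$ be the flat $2$-dimensional cone of angle $\theta$, with metric $dz^2$, and let $\HH^5_\theta$ be the space $(0,\infty)\times\R^2\times C_\theta$ with the metric $s^{-2}(ds^2+dy^2+dz^2)$. Its \emph{axis} is the copy of $\HH^3$ over the cone point. The link of a point of the axis is the spherical join of $S^2$ with a circle of length $\theta$. Hence $\HH^5_\theta$ is $\operatorname{CAT}(-1)$ when $\theta\geqslant2\pi$ \cite[II.3.14, II.3.15 \& II.4.1]{BH}, and in this case its horoballs $\{s\geqslant s_0\}$ are convex.

\begin{lemma}
\label{lem:local}
The space $W$ is locally isometric to $\HH^5_{8\pi/3}$, with the preimage of $\Sigma$ corresponding to the axis. In particular, it is locally $\operatorname{CAT}(-1)$.
\end{lemma}

\begin{proof}
We use the standard fact that a piecewise hyperbolic PL manifold, with total angle $2\pi$ around each face of codimension $2$, is locally isometric to hyperbolic space. (By induction on $k\geqslant3$, the link of a face of codimension $k$ is a closed manifold of constant curvature $1$. It is a PL sphere, hence simply connected, hence round.) By Lemma \ref{lem:valence}, this fact applies to $Y\smallsetminus\Sigma$, while the total angle around a special ridge is $4\pi/3$.

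Let $y\in\Sigma$ lie over $T_i$. The map $\rho=\rho_i\times\mathrm{id}$ is an isometry of $Y$, and is simplicial on the barycentric subdivision. As $Y$ is open in $T\times\R$, the point $y$ has an invariant neighbourhood $U$ which is a product of balls in $\R^3\times\R^2$, in which $\Sigma$ is given by $\R^3\times\{0\}$ and $\rho$ acts as $(1,-1)$.

Let $\widehat U$ be the threefold cyclic cover of $U/\rho$ branched along $\Sigma$. It is a PL manifold, and in the induced piecewise hyperbolic structure the angle around the branch set is $3\cdot\frac12\cdot\frac{4\pi}3=2\pi$. Hence $\widehat U$ is locally isometric to $\HH^5$. A generator of the deck group is an isometry of order $3$ with $3$-dimensional fixed set, and so is locally a rotation about a copy of $\HH^3$. Therefore $U/\rho$ is modelled on $\HH^5_{2\pi/3}$. Near any point over $y$, the space $W$ is the fourfold cyclic cover of $U/\rho$ branched along $\Sigma$, and so is modelled on $\HH^5_{8\pi/3}$.
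\end{proof}

\subsection{The cusps}
Choose disjoint closed horoballs about the ten ideal vertices of $O$, permuted by the symmetries of $O$, and so small that each meets only the faces incident to its centre. Their intersections with the cells of $W$ match up along faces. We call the components of their union the \emph{cusps} of $W$.

A cusp is a product $C\times[0,\infty)$, where the cross-section $C$ is glued from vertex links of cells. The second coordinate is the \emph{depth}, and at depth $d$ lengths in $C$ are scaled by $e^{-d}$. Extended by zero, the depth is a $1$-Lipschitz function on $W$.

\begin{lemma}
\label{lem:cusps}
The cusps of $W$ are locally convex. They correspond bijectively to the components $L$ of $\partial M$, in such a way that the inclusion $L\to W$ is homotopic to a homotopy equivalence onto the corresponding cusp.
\end{lemma}

\begin{proof}
Let $y$ lie in the frontier of a cusp. The pieces of horoballs through $y$ are all centred at the same ideal vertex of the carrier of $y$. So in the local model at $y$ the cusp is a horoball, whose centre is an ideal point of the axis if $y$ lies over $\Sigma$. This gives local convexity.

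Let $\overline X$ be obtained from $X$ by adding a cone point $v_L$ for each component $L$ of $\partial M$, and extend $p$ by $p(v_L)=0$. For $m\geqslant0$ set
\[
K_m=\{(\xi,t)\in\overline X\times\R:h_{-m}(p(\xi))\leqslant t\leqslant h_m(p(\xi))\}.
\]
This finite complex is the union of $K_0=\overline X\times\{0\}$, triangulated by the lift of $\tau_0$, and the cells of layers $-m,\dots,m-1$ with their vertices restored. Its vertices are the points $(v_L,0)$.

The functions $h_{\pm m}$ are PL and vanish at $0\in V$, so near $0$ they agree with positively homogeneous functions $h'_{\pm m}$. Hence $(v_L,0)$ has a neighbourhood in $K_m$ which is a cone on
\[
\{(\xi,t)\in L\times\R:h'_{-m}(p(\xi))\leqslant t\leqslant h'_m(p(\xi))\},
\]
and this set deformation retracts to $L\times\{0\}$. Thus the link of $(v_L,0)$ in $K_0$, which is a copy of $L$, includes into its link in $K_m$ by a homotopy equivalence. The cross-sections of the cusps are the increasing unions of these links as $m\to\infty$, and the lemma follows.
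\end{proof}

Recall that a family of subgroups $\{H_L\}$ of $G$ is \emph{malnormal} if $gH_Lg^{-1}\cap H_{L'}\neq1$ implies that $L=L'$ and $g\in H_L$.

\begin{proposition}
\label{prop:centralisers}
\leavevmode
\begin{enumerate}
\item The manifold $M$ is aspherical.
\item The groups $H_L=\pi_1(L)$, for $L$ a component of $\partial M$, inject into $G$ and form a malnormal family.
\item Every non-trivial element of $G$ has infinite cyclic centraliser.
\end{enumerate}
\end{proposition}

\begin{proof}
With $\psi$ and $r$ as in Lemma \ref{lem:lift}, the map
\[
\Psi(\xi,t)=\big(\psi(\xi),\,t-h_r(p(\xi))\big)
\]
is a lift of $\Phi^r$ to $W$. It is an isometry which shifts the layers by $r$, so $\langle\Psi\rangle$ acts freely and properly, and $N=W/\langle\Psi\rangle$ consists of finitely many cells. The depth is a proper $1$-Lipschitz function on $N$, and so $N$ is complete. By Lemma \ref{lem:local} and the Cartan--Hadamard theorem \cite[II.4.1]{BH}, the common universal cover $\widetilde W$ of $W$ and $N$ is a proper $\operatorname{CAT}(-1)$ space. This proves (1).

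Call a component of the preimage of a cusp in $\widetilde W$ a \emph{horoball}. Horoballs are closed, connected and locally convex, and hence convex \cite[II.4.14]{BH}. By Lemma \ref{lem:cusps}, the groups $H_L$ therefore inject into $G$, and the $G$-set of horoballs is $\bigsqcup_L G/H_L$.

The vertical rays in a horoball $B$ are geodesics, and the distance between any two of them tends to $0$. They thus define a single point $\omega_B$ at infinity, and every element of the stabiliser of $B$ has translation length $0$. Points of depth $d$ in distinct horoballs are at least $2d$ apart, so $\omega_B\neq\omega_{B'}$ when $B\neq B'$. An element of $G$ stabilising both $B$ and $B'$ preserves the geodesic from $\omega_B$ to $\omega_{B'}$, and having translation length $0$ it fixes this geodesic pointwise. It is therefore trivial. This proves (2).

Let $g\in G\smallsetminus\{1\}$. If $g$ stabilises a horoball then this horoball is unique, and so is stabilised by the centraliser $C_G(g)$. Hence $C_G(g)$ lies in a conjugate of some $H_L$. This is a torsion-free hyperbolic group by Lemma \ref{lem:boundary}, and so $C_G(g)\cong\Z$.

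If $g$ stabilises no horoball then it moves each point of depth $d$ by at least $2d$. A minimising sequence $(y_k)$ for the displacement of $g$ therefore has bounded depth, so there are $g_k\in\pi_1(N)$ such that the points $g_ky_k$ lie in a compact set. By properness of the action, after passing to a subsequence the element $g_kgg_k^{-1}$ is constant and $g_ky_k$ converges. So the displacement of $g$ attains its minimum, which is positive as the action is free. Thus $g$ has an axis, and the axis is unique since $\widetilde W$ is $\operatorname{CAT}(-1)$. The group $C_G(g)$ acts freely and properly on this line by isometries, and again $C_G(g)\cong\Z$.
\end{proof}


\section{Non-hyperbolicity}
\label{sec:nonhyp}
In this section we prove Theorem \ref{thm:main:intro} and Corollary \ref{cor:closed:intro}. We begin with a short proof that $G$ is not hyperbolic. It uses the effect of the monodromy on the $\ell^1$-seminorm, which Martelli noted for his fibre \cite{Martelli}.

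\begin{lemma}
\label{lem:nonhyp}
The group $G$ is not hyperbolic.
\end{lemma}

\begin{proof}
If $G$ is hyperbolic then every class in $H^2(G;\R)$ is bounded \cite{Mineyev}, and so the $\ell^1$-seminorm is a norm on the finite-dimensional space $H_2(G;\R)=H_2(X;\R)$. As $\psi_*$ preserves this norm, all of its eigenvalues have modulus $1$.

On the other hand, $p$ maps $M$ to the complement of a ball in $T$ with non-zero degree. So $p_*\colon H_2(X;\R)\to H_2(T;\R)=\bigwedge^2V$ is onto, and it intertwines $\psi_*$ with $\varphi^r_*$. The latter has $\big((1+\sqrt5)/2\big)^{2r}$ as an eigenvalue, a contradiction.
\end{proof}

\p{Embeddings into hyperbolic groups}
For the stronger conclusion we use a standard consequence of the Bestvina--Paulin construction \cite{Paulin} and of Rips' theory of stable actions on $\R$-trees \cite[Theorem 9.5]{BF}; see \cite{Bestvina} for an account.

\begin{theorem}[Bestvina, Feighn, Paulin, Rips]
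\label{thm:Rips}
Let $K$ be a finitely presented group which is not virtually cyclic, and let $\Gamma$ be a hyperbolic group. If there are infinitely many pairwise non-conjugate monomorphisms $K\to\Gamma$, then $K$ splits non-trivially over a virtually cyclic, possibly finite, subgroup.
\end{theorem}

We must therefore rule out such splittings. The strategy of playing an automorphism off against the absence of splittings is that of \cite{IMM}.

\begin{lemma}
\label{lem:nosplit}
The group $G$ has no non-trivial splitting over a trivial or infinite cyclic subgroup.
\end{lemma}

\begin{proof}
We take homology with $\Z/2$ coefficients. Note that the vertex groups of a non-trivial amalgam or HNN-extension have infinite index.

Subgroups of infinite index in $H_L$ are fundamental groups of non-compact aspherical $3$-manifolds, and so have trivial third homology. Since $H_3(H_L)\neq0$, the Mayer--Vietoris sequence shows that $H_L$ has no splitting of the given kind.

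Suppose that $G=A\ast_CB$ or $G=A\ast_C$ is such a splitting. By the above, each $H_L$ is conjugate into a vertex group. Choosing one such conjugate for each $L$ gives a class $c_L$ in $H_3(A)$ or $H_3(B)$ which maps to $[L]\in H_3(M)=H_3(G)$. We may assume that the set $J$ of components assigned to $A$ is non-empty. As $H_3(C)=0$, the map $H_3(A)\oplus H_3(B)\to H_3(G)$, respectively $H_3(A)\to H_3(G)$, is injective. We have $\sum_L[L]=0$ in $H_3(M)$, and so $\sum_{L\in J}c_L=0$ in $H_3(A)$.

Let $M_A$ be the cover of $M$ corresponding to $A$. The classes $c_L$, $L\in J$, are represented by distinct compact components of $\partial M_A$. But $M_A$ is connected and non-compact, so $H_4(M_A,\partial M_A)=0$, and $H_3(\partial M_A)$ injects into $H_3(M_A)=H_3(A)$. This is a contradiction.
\end{proof}

\begin{proposition}
\label{prop:noembed}
The group $G$ embeds into no hyperbolic group.
\end{proposition}

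\begin{proof}
Fix a boundary subgroup $H=H_L$. A positive power of $\Psi$ preserves the corresponding cusp of $W$, and so induces an automorphism of $G$ preserving $H$. By Mostow rigidity, $\operatorname{Out}(H)$ is finite. Taking a further power and composing with an inner automorphism, we obtain an automorphism $\eta$ of $G$ which fixes $H$ pointwise. The homomorphism $p_*\colon G\to\pi_1(T)=\Lambda$ has image of finite index, and $p_*\eta=\varphi^np_*$ for some $n\geqslant1$. Hence $\eta$ has infinite order.

Suppose that $\iota\colon G\to\Gamma$ is a monomorphism with $\Gamma$ hyperbolic. The monomorphisms $\iota\eta^k$, $k\in\Z$, are distinct and agree on $H$. An element of $\Gamma$ conjugating one of them to another therefore centralises $\iota(H)$. This subgroup is non-elementary, so its centraliser is finite. Hence each conjugacy class of monomorphisms contains only finitely many of the $\iota\eta^k$, and there are infinitely many classes. As $G$ is finitely presented and torsion-free, Theorem \ref{thm:Rips} now contradicts Lemma \ref{lem:nosplit}.
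\end{proof}

\begin{theorem}[Theorem \ref{thm:main:intro}]
\label{thm:main}
The group $G=\pi_1(M)$ has the following properties:
\begin{enumerate}
\item $G$ has a finite $3$-dimensional classifying space, and has cohomological dimension $3$;
\item every non-trivial element of $G$ has infinite cyclic centraliser, so that $G$ is AH, weakly AH and $\BS$-free;
\item $G$ is not hyperbolic, and embeds into no hyperbolic group.
\end{enumerate}
\end{theorem}

\begin{proof}
Triangulate $M$. As $M$ is compact and connected with non-empty boundary, its $4$-simplices can be collapsed one at a time, starting from the boundary. This leaves a finite complex of dimension at most $3$, which is aspherical by Proposition \ref{prop:centralisers}(1). The subgroups $H_L$ have cohomological dimension $3$, and (1) follows.

Centralisers are infinite cyclic by Proposition \ref{prop:centralisers}(3). Any group with this property is AH, and hence weakly AH and $\BS$-free \cite[Lemmas 2.2 \& 4.1]{GKL}. Finally, (3) is Lemma \ref{lem:nonhyp} and Proposition \ref{prop:noembed}.
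\end{proof}

\p{Closed manifolds}
The malnormality of the boundary subgroups lets us double $M$ without enlarging centralisers.

\begin{corollary}[Corollary \ref{cor:closed:intro}]
\label{cor:closed}
There exists a closed aspherical smooth $4$-manifold whose fundamental group is AH, but is not hyperbolic and embeds into no hyperbolic group.
\end{corollary}

\begin{proof}
Consider the double of $M$ along $\partial M$. It is aspherical, as $M$ is aspherical with aspherical $\pi_1$-injective boundary. Its fundamental group $\widehat G$ splits as a graph of groups with two vertex groups, both copies of $G$, and with edge groups $H_L$. As $\widehat G$ contains $G$, it embeds into no hyperbolic group.

By Proposition \ref{prop:centralisers}(2), a non-trivial element $g\in\widehat G$ fixes at most one edge of the Bass--Serre tree. If $g$ is elliptic then its fixed set is a vertex or an edge. There are no inversions, so the centraliser of $g$ lies in a vertex stabiliser and is infinite cyclic. If $g$ is hyperbolic then its centraliser acts faithfully by translations on its axis, and is again infinite cyclic. Hence $\widehat G$ is AH by \cite[Lemma 2.2]{GKL}.
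\end{proof}


\section{AH versus weakly AH in dimension three}
\label{sec:chain}
In this section we prove Theorem \ref{thm:chain:intro}. What remains is to compute the cohomological dimension of Adian's groups, and this is a short deduction from two known results.

Let $B=B(m,n)$ be the free Burnside group of rank $m\geqslant2$ and sufficiently large odd exponent $n$, which is an infinite torsion group. Firstly, Adian \cite{Adian} constructed a central extension
\[
1\to\Z\to K\to B\to1
\]
with $K$ torsion-free. Secondly, Ol'shanskii gave an aspherical presentation of $B$ with $m$ generators and with relators of the form $a^n$. Its relation module is the direct sum of the permutation modules $\Z[B/\langle a\rangle]$, one for each relator \cite[Chapters 6 \& 10]{Olshanskii}; see also \cite{MT}. That is, there is an exact sequence of $\Z B$-modules
\begin{equation}
\label{eq:relation}
0\to\bigoplus_a\Z[B/\langle a\rangle]\to(\Z B)^m\to\Z B\to\Z\to0.
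\end{equation}

\begin{proposition}
\label{prop:Adian}
The group $K$ is weakly AH, is not AH, and has cohomological dimension $3$.
\end{proposition}

\begin{proof}
The first two assertions are \cite[Lemma 5.1]{GKL}. As free groups are AH, they imply by \cite[Theorem 4.2]{GKL} that the dimension is at least $3$.

Regard \eqref{eq:relation} as a sequence of $\Z K$-modules. Each of its first three non-zero terms is a direct sum of modules $\Z[K/C]$, where $C$ is the preimage of a finite subgroup of $B$. Such a group $C$ is torsion-free and virtually $\Z$, so $C=\langle z\rangle$ is infinite cyclic. Right multiplication by $z-1$ then gives an exact sequence
\[
0\to\Z K\to\Z K\to\Z[K/C]\to0.
\]
Thus $\Z$ has a resolution of length $2$ by $\Z K$-modules of projective dimension at most $1$, and so has projective dimension at most $3$.
\end{proof}

In particular, \cite[Question 1.4]{GKL} has a negative answer.

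\begin{theorem}[Theorem \ref{thm:chain:intro}]
\label{thm:chain}
Among finitely generated groups of cohomological dimension $3$, each of the inclusions
\[
\text{hyperbolic}\subset\text{AH}\subset\text{weakly AH}\subset\text{$\BS$-free}
\]
is proper. The first is proper even among groups with finite $3$-dimensional classifying spaces.
\end{theorem}

\begin{proof}
The groups in question are torsion-free, so the inclusions hold by \cite[Lemmas 2.2 \& 4.1]{GKL}. They are proper by Theorem \ref{thm:main}, Proposition \ref{prop:Adian} and \cite[Theorem 6.10]{GKL} respectively.
\end{proof}


\end{document}
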